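\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks, citecolor=blue]{hyperref}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\BirAut}{BirAut}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}

\title[Birational automorphism groups of foliations]{On the Birational Automorphism Groups of Foliations}
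\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we extend the regularization theorem of Cantat and Favre for symmetries of foliated surfaces to higher dimension. If a foliation has a minimal model, then its whole birational automorphism group preserves a fibration and acts on a projective model of the base by pseudo-automorphisms. If moreover the foliation has rank or co-rank one, no algebraic part and no first integral, then the group acts on the fibers by affine maps of homogeneous spaces, up to a cyclic cover. On threefolds the results hold with no assumption on singularities or minimal models. In particular, a primitive subgroup of the Cremona group of $\PP^3$ which preserves a foliation is conjugate to a group of pseudo-automorphisms or comes from monomial maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

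The minimal model program for a foliation is expected to end with a Mori fiber space or with a minimal model. For co-rank one foliations on threefolds, Mascharak \cite{Mas24} showed that the Mori fiber spaces so obtained are connected by foliated Sarkisov links; see also \cite{CLW25}. One motivation is the study of the group $\BirAut_{\cF}(X)$ of birational self-maps of $X$ which preserve $\cF$. In \cite[Section 6]{Mas24} it is asked, for F-dlt Mori fiber spaces, whether such groups give interesting subgroups of the Cremona group of $\PP^3$. Here we study these groups for arbitrary foliations.

If $\cF$ has a rational first integral, or if its leaves are covered by algebraic curves (as happens for foliated Mori fiber spaces), then $\BirAut_{\cF}(X)$ preserves an evident fibration, and it can contain a whole Cremona group of lower dimension. We call $\cF$ \textbf{fully transcendental} when neither happens. This is the essential case.

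For surfaces it was settled by Cantat and Favre \cite[Theorem 1.2]{CF03}. Apart from rational fibrations, $\BirAut_{\cF}(X)$ acts biregularly on some model unless it comes from monomial maps. Their work builds on results of Brunella \cite{Bru} and Pereira--S\'anchez \cite{PS02}. In higher dimension, Lo Bianco, Pereira, Rousseau and Touzet \cite{LPRT22} studied the transverse action of the symmetries of transversely projective foliations of co-rank one. Cascini, Mascharak and Spicer \cite{CMS26} proved that in rank one the output of the MMP run from a given variety is unique. As they point out, the minimal model in a birational class is still not unique, so birational automorphisms need not act on it regularly, even in codimension one.

Our main theorem measures this failure. The terms are explained in Section \ref{s:prelim}. Roughly, ``fiberwise affine'' means that a cyclic cover of the generic fiber is birational to a homogeneous space, on which the group acts by isomorphisms of homogeneous spaces.

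\begin{theorem}\label{MT}
Let $\cF$ be a foliation on a normal projective variety $X$, and let $\Gamma=\BirAut_{\cF}(X)$. Assume that $\cF$ has a minimal model. Then there is a $\Gamma$-equivariant fibration $\pi:X\dashrightarrow Y$, birational to the nef reduction of $K_{\cF}$ on the minimal model, with the following properties.
\begin{enumerate}
\item $Y$ is projective, $\Q$-factorial and terminal, and $\Gamma$ acts on $Y$ by pseudo-automorphisms.
\item If $\cF$ is fully transcendental of rank one or co-rank one, then $\Gamma$ is fiberwise affine. Moreover, the kernel of its action on $Y$ is metabelian or isomorphic to a subgroup of a complex algebraic group.
\end{enumerate}
\end{theorem}

Fully transcendental foliations have minimal models in dimension at most three. By a theorem of McQuillan, so do those of rank one with canonical singularities on projective manifolds of any dimension (see Theorem \ref{existence}). On threefolds we obtain the following unconditional statement.

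\begin{theorem}[cf. {\cite[Theorem 1.2]{CF03}}]\label{MT2}
Let $\cF$ be a fully transcendental foliation, with arbitrary singularities, on a normal projective threefold $X$, and let $\Gamma=\BirAut_{\cF}(X)$. Then one of the following holds.
\begin{enumerate}
\item $\Gamma$ acts by pseudo-automorphisms on a projective $\Q$-factorial terminal model of $X$.
\item $\Gamma$ is fiberwise affine for an equivariant fibration $X\dashrightarrow Y$, where $Y$ is smooth and projective of dimension at most two, and $\Gamma$ acts on $Y$ through an algebraic subgroup of $\Aut(Y)$.
\end{enumerate}
\end{theorem}

A group of birational self-maps of $X$ is \textbf{primitive} if it preserves no fibration $X\dashrightarrow B$ with $0<\dim B<\dim X$.

\begin{corollary}\label{C1}
Let $X$ be a projective threefold, and let $\Gamma\subset\BirAut(X)$ be a primitive subgroup which preserves a foliation of rank one or two. Then either $\Gamma$ acts by pseudo-automorphisms on a projective $\Q$-factorial terminal model of $X$, or $X$ is birational to a cyclic quotient of $(\C^*)^3$ and $\Gamma$ lifts to a subgroup of $(\C^*)^3\rtimes\GL_3(\Z)$. In both cases the dynamical degrees of all elements of $\Gamma$ are algebraic integers.
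\end{corollary}

We also get a birational analogue of the theorem of Fujiki and Lieberman \cite{Fuj78,Lie78} on automorphism groups.

\begin{corollary}\label{C2}
In the setting of Theorem \ref{MT}(2), $\Gamma$ has normal subgroups $\Gamma_2\subset\Gamma_1$ such that $\Gamma/\Gamma_1$ embeds in some $\GL_\rho(\Z)$, $\Gamma_1/\Gamma_2$ embeds in a complex algebraic group, and $\Gamma_2$ is metabelian or embeds in a complex algebraic group. In particular, every subgroup of $\Gamma$, finitely generated or not, is virtually solvable or contains a non-abelian free group.
\end{corollary}

\begin{remark}
Two questions are left open. In dimension at least four, the existence of a minimal model is a hypothesis except where it is already known. Also, we do not classify the pseudo-automorphisms in Theorem \ref{MT2}(1), whereas the corresponding automorphisms of surfaces are classified in \cite[Theorem 1.1]{CF03}.
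\end{remark}

The proof in \cite{CF03} rests on the classification of birational maps of surfaces by degree growth. We use instead the nef class $K_{\cF}$. In Section \ref{s:base} we regularize any group which fixes a rational nef class on the base of its nef reduction. This combines the quasi-minimal models of Prokhorov and Shramov \cite{PrS14} with the device, used for instance in \cite{LP20}, of adding a large multiple of a nef Cartier divisor to the canonical class. In Section \ref{s:fibers} we construct a homogeneous structure on the fibers which is preserved by all symmetries at once. That argument is inspired by the differential Galois theory of equations without movable singularities \cite{Bui86}; in co-rank one we also use a theorem of Druel and Ou \cite{DO22}. The main results are proved in Section \ref{s:proof}, and the final section contains examples.

\section{Preliminaries}\label{s:prelim}

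We work over $\C$. Algebraic groups are of finite type, but not necessarily linear. A \emph{fibration} is a dominant rational map with geometrically irreducible generic fiber. A \emph{pseudo-automorphism} is a birational self-map which is an isomorphism in codimension one.

A foliation on a normal variety $X$ is a saturated subsheaf $\cF\subset T_X$ closed under the Lie bracket. We always assume $0<\operatorname{rank}\cF<\dim X$. Its canonical divisor is given by $\cO_X(K_{\cF})=(\det\cF)^*$. It has \emph{canonical singularities} if $K_{\cF}$ is $\Q$-Cartier and, for every proper birational morphism $p:W\to X$ from a normal variety, the exceptional divisor $K_{\cF_W}-p^*K_{\cF}$ is effective.

\begin{definition}
The \emph{algebraic part} of $\cF$ is its largest algebraically integrable subfoliation. Its leaf through a very general point contains every subvariety through that point tangent to $\cF$ (see \cite[Section 2]{LPT18}). If it is zero, $\cF$ is \emph{purely transcendental}. If in addition every rational first integral of $\cF$ is constant, $\cF$ is \emph{fully transcendental}.
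\end{definition}

Both properties are preserved by generically finite covers. We use two facts. If all rational first integrals are constant, then the leaf through a very general point is Zariski dense \cite{Bon06}. If $\cF$ is a purely transcendental foliation on a projective manifold, then $K_{\cF}$ is pseudo-effective \cite{CP19}.

\begin{definition}
A \emph{minimal model} of $\cF$ is a birationally equivalent foliation $\cF'$ on a normal projective variety $X'$, such that $\cF'$ has canonical singularities and $K_{\cF'}$ is nef. In co-rank one we also require $X'$ to be klt.
\end{definition}

\begin{theorem}\label{existence}
A purely transcendental foliation $\cF$ on a normal projective variety $X$ has a minimal model in each of the following cases:
\begin{enumerate}
\item $\dim X\leqslant 3$;
\item $X$ is smooth and $\cF$ has rank one and canonical singularities.
\end{enumerate}
\end{theorem}

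\begin{proof}
These are known results. For surfaces see \cite{Bru}. On a threefold, a foliation of co-rank one has a smooth model with simple, hence canonical, singularities \cite{Can04}. A foliation of rank one has a model with canonical singularities on a threefold with quotient singularities \cite{MP13}. The canonical divisor is pseudo-effective, so the MMP of \cite{CS21}, respectively \cite{CS20}, makes it nef. The MMP does not decrease foliated discrepancies, and in co-rank one it keeps the variety klt. Case (2) is due to McQuillan \cite{McQ05}; see also the introduction of \cite{CS20}.
\end{proof}

\begin{definition}
Let $L$ be a $\Q$-Cartier divisor on a normal projective variety $X$. A birational self-map $g$ \emph{fixes} $L$ if $p^*L\equiv q^*L$, where $p,q:W\to X$ is a resolution of $g=q\circ p^{-1}$.
\end{definition}

\begin{lemma}\label{fixed}
If $\cF$ has canonical singularities and $K_{\cF}$ is nef, then every $g\in\BirAut_{\cF}(X)$ fixes $K_{\cF}$.
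\end{lemma}

\begin{proof}
We have $K_{\cF_W}\equiv p^*K_{\cF}+E_p\equiv q^*K_{\cF}+E_q$, where $E_p\geqslant0$ is $p$-exceptional and $E_q\geqslant 0$ is $q$-exceptional. The divisor $E_p-E_q$ is $p$-nef and $p_*(E_q-E_p)\geqslant0$. The negativity lemma gives $E_q\geqslant E_p$, and by symmetry $E_p=E_q$.
\end{proof}

\begin{theorem}\label{nefred}
Let $L$ be a nef $\Q$-Cartier $\Q$-divisor on a normal projective variety $X$.
\begin{enumerate}
\item \textup{\cite[Theorem 2.1]{BCE}} There is a fibration $\pi:X\dashrightarrow Y$, the \emph{nef reduction}, which restricts to a proper morphism $X^\circ\to Y^\circ$ of dense open sets, such that $L$ is numerically trivial on the general fiber, and $L\cdot C>0$ for every curve $C$ through a very general point which is not contracted by $\pi$.
\item \textup{\cite{Leh15}, \cite[Lemma 3.1]{LP20}} We can choose $Y$ smooth and projective, together with a resolution $\mu:X'\to X$ of $\pi$, so that $\mu^*L\equiv(\pi\circ\mu)^*M$ for some $\Q$-divisor $M$ on $Y$.
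\end{enumerate}
\end{theorem}

Finally, let $\pi:X\dashrightarrow Y$ be a fibration which is equivariant for a group $\Gamma$. Put $k=\C(Y)$, and let $F$ be the geometric generic fiber, defined over $\bar k$. An element $g\in\Gamma$ induces an automorphism of $k$. For any extension $\sigma$ of it to $\bar k$, we can view $g$ as a birational map $F\dashrightarrow F^\sigma$ over $\bar k$, where the superscript denotes base change.

\begin{definition}\label{affine}
We say that $\Gamma$ is \emph{fiberwise affine} if there are a connected algebraic group $G$ over $\bar k$, a homogeneous space $O$ under $G$, and a dominant map $O\dashrightarrow F$ inducing a finite cyclic extension of function fields, such that:
\begin{enumerate}
\item each of the maps $g:F\dashrightarrow F^\sigma$ lifts to a birational map $O\dashrightarrow O^\sigma$;
\item every such lift is an isomorphism, and is equivariant with respect to an isomorphism of algebraic groups $G\to G^\sigma$.
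\end{enumerate}
\end{definition}

Note that (2) applies in particular to the deck transformations. Since $\bar k$ is abstractly isomorphic to $\C$, results on complex varieties apply to $F$.

\section{Groups Fixing a Nef Divisor}\label{s:base}

No foliation appears in this section. For a pseudo-effective divisor $D$ on a projective manifold, $N_\sigma(D)$ denotes the negative part of its Nakayama--Zariski decomposition \cite[Chapter III]{Nak04}. It depends only on the numerical class of $D$. If $p$ is a birational morphism of projective manifolds and $R\geqslant0$ is $p$-exceptional, then
\begin{equation}\label{eq:N}
N_\sigma(p^*D+R)=N_\sigma(p^*D)+R,\qquad p_*N_\sigma(p^*D)=N_\sigma(D).
\end{equation}

\begin{theorem}\label{base}
Let $X$ be a normal projective variety, and let $\Gamma\subset\BirAut(X)$ be a subgroup which fixes a nef $\Q$-Cartier $\Q$-divisor $L$. Then the nef reduction of $L$ is $\Gamma$-equivariant, and its base has a projective $\Q$-factorial terminal model $Y'$ on which $\Gamma$ acts by pseudo-automorphisms. Moreover, $\Gamma$ fixes a nef Cartier divisor $M'$ on $Y'$ which has positive degree on every curve through a very general point.
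\end{theorem}

\begin{proof}
\textbf{Step 1: descent to the base.} The fiber of $\pi$ through a very general point $x$ is the union of $x$ and the irreducible $L$-trivial curves through $x$. An element $g\in\Gamma$ preserves the $L$-degree of curves through a general point. Hence it maps very general fibers to fibers, and $\pi$ is equivariant.

Take $Y$ and $M$ as in Theorem \ref{nefred}(2). We may assume $d=\dim Y>0$. The divisor $M$ is nef. It is fixed by $\Gamma$, because pull-back by a surjective morphism is injective on numerical classes. A curve through a very general point of $Y$ is the image of a curve through a very general point of $X$, so it has positive $M$-degree. After rescaling, we assume that $M$ is Cartier. Put
\[
D=K_Y+2dM.
\]

\textbf{Step 2: $D$ is pseudo-effective.} Otherwise, by \cite{BDPP13}, there is a covering family of irreducible curves $C$ with $D\cdot C<0$, that is, $-K_Y\cdot C>2d\,M\cdot C\geqslant0$. By bend and break \cite[Theorem 5]{MM86}, through every point of $C$ there is a rational curve $B$ with
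\[
M\cdot B\leqslant 2d\,\frac{M\cdot C}{-K_Y\cdot C}<1.
\]
Since $M$ is nef and Cartier, $M\cdot B=0$. This contradicts Step 1.

\textbf{Step 3: construction of $Y'$.} Let $A$ be ample. Choose a rational number $\epsilon>0$ so small that $N_\sigma(D+\epsilon A)$ and $N_\sigma(D)$ have the same support. As $2dM+\epsilon A$ is ample, there is a klt pair $(Y,\Delta)$ with $\Delta\sim_{\Q}2dM+\epsilon A$. By \cite[Corollary 1.4.2]{BCHM}, the $(K_Y+\Delta)$-MMP with scaling of a multiple of $A$ ends with a log terminal model $\phi:Y\dashrightarrow Y'$. The divisors contracted by $\phi$ are exactly the components of $N_\sigma(K_Y+\Delta)$, hence of $N_\sigma(D)$.

We claim that every step is $K$-negative and $M$-trivial. Assume that this holds up to the model $Y_i$. Then $Y_i$ is terminal, and the transform $M_i$ is nef and Cartier by the contraction theorem. For some $\lambda>0$, the next ray $R$ satisfies
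\[
(D_i+\epsilon A_i)\cdot R<0,\qquad (D_i+(\epsilon+\lambda)A_i)\cdot R=0.
\]
Thus $A_i\cdot R>0$ and $D_i\cdot R<0$, so $K_{Y_i}\cdot R<0$. By the bound on the length of extremal rays, $R$ is spanned by a curve $C$ with $-K_{Y_i}\cdot C\leqslant2d$. Then $2d\,M_i\cdot C<2d$, so $M_i\cdot C=0$. This proves the claim.

It follows that $Y'$ is $\Q$-factorial and terminal, and that $M'=\phi_*M$ is a nef Cartier divisor with the same pull-back as $M$ on a common resolution.

\textbf{Step 4: the action on $Y'$.} Let $g\in\Gamma$, and let $p,q:W\to Y$ be a smooth resolution of its action on $Y$. Put
\[
D_W=K_W+2d\,p^*M\equiv K_W+2d\,q^*M.
\]
We have $D_W=p^*D+R_p$, where $R_p\geqslant0$ is supported on the whole exceptional divisor of $p$. By \eqref{eq:N}, a prime divisor $E\subset W$ lies in $N_\sigma(D_W)$ if and only if it is $p$-exceptional or $p(E)$ is a component of $N_\sigma(D)$. By Step 3, this happens if and only if $E$ is contracted by $\phi\circ p$.

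The same argument applies to $q$. So the birational contractions $\phi\circ p$ and $\phi\circ q$ contract the same divisors, and $g$ is a pseudo-automorphism of $Y'$.
\end{proof}

Pseudo-automorphisms of $Y'$ act linearly on $N^1(Y')$. They preserve the pseudo-effective cone and the lattice of classes of Weil divisors.

\begin{lemma}\label{lowdim}
In Theorem \ref{base}, suppose that $\dim Y'\leqslant2$. Then $\Gamma$ acts on $Y'$ through an algebraic subgroup of $\Aut(Y')$.
\end{lemma}

\begin{proof}
Here $Y'$ is smooth and $\Gamma$ acts by automorphisms. It suffices to show that the image of $\Gamma$ in $\GL(N^1(Y'))$ is finite, as $\Gamma$ then fixes an ample class. If it is infinite, then $Y'$ is a surface and some $g\in\Gamma$ acts on $N^1(Y')$ with infinite order.

Suppose that $g^*\theta=\lambda\theta$ for a non-zero nef class $\theta$ and $\lambda>1$. Then $\theta\cdot M'=0$, so $\theta$ and $M'$ are proportional by the Hodge index theorem. This is absurd, since $M'\not\equiv0$ is fixed.

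Hence $g$ is parabolic, and it preserves a genus one fibration (\cite{Giz80}; see \cite[Section 2.2]{CF03}). The class $f$ of a fiber satisfies $M'\cdot f>0$. So $g$ fixes the class $M'+f$, which has positive square. By the Hodge index theorem $g^*$ has finite order, a contradiction.
\end{proof}

\begin{remark}
In any dimension, the image of $\Gamma$ in $\GL(N^1(Y'))$ is finite if $K_{Y'}+tM'$ is big for some $t$, because it then fixes an interior point of the pseudo-effective cone. When $Y'$ is not uniruled, this bigness is predicted by generalised abundance \cite{LP20}, a proof of which has been announced in \cite{OAI26}. We do not use this below.
\end{remark}

\section{The Action on the Fibers}\label{s:fibers}

Throughout this section, $\cF$ is a fully transcendental foliation and $(X,\cF)$ is a minimal model. We put $\Gamma=\BirAut_{\cF}(X)$ and let $\pi:X\dashrightarrow Y$ be the nef reduction of $K_{\cF}$. It is equivariant by Lemma \ref{fixed} and Theorem \ref{base}. We write $k=\C(Y)$, and $\Gamma_2$ for the kernel of the action on $Y$. We take $Y^\circ$ smooth and affine and $X^\circ\to Y^\circ$ flat, and shrink $Y^\circ$ when needed.

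We first treat the case where $\cF$ has no vertical direction. The rank is arbitrary.

\begin{proposition}\label{transverse}
Suppose that $\cF\to\pi^*T_Y$ is generically injective. Then $\Gamma$ is fiberwise affine, with $O$ an open subset of the geometric generic fiber, and $\Gamma_2$ embeds in an algebraic group over $\bar k$.
\end{proposition}

\begin{proof}
\textbf{Step 1: regular vector fields.} Let $r$ be the rank of $\cF$. Choose $y_1,\dots,y_r\in\cO(Y^\circ)$ whose differentials are generically independent on $\cF$. Then $dy_1\wedge\dots\wedge dy_r$ defines a non-zero section of $\cO_X(K_{\cF})$ over $X^\circ$. Its divisor is effective and numerically trivial on the general fiber, so it does not dominate $Y$. After shrinking, the map
\[
(dy_1,\dots,dy_r):\cF|_{X^\circ}\longrightarrow\cO_{X^\circ}^{\,r}
\]
is an isomorphism in codimension one between reflexive sheaves, hence an isomorphism.

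Let $v_1,\dots,v_r$ be the sections of $\cF|_{X^\circ}$ with $v_i(y_j)=\delta_{ij}$. They are derivations of $\cO_{X^\circ}$. So they preserve $H^0(X^\circ,\cO_X)=\cO(Y^\circ)$, and hence $k$. Consequently $V=\bigoplus kv_i$ is precisely the set of rational vector fields which are tangent to $\cF$ and preserve $k$. This description shows that $\Gamma$ preserves $V$. Also, $\Gamma_2$ fixes each $v_i$.

\textbf{Step 2: finitely many symmetries.} Let $\Sigma\subset\Gamma$ be a finite set containing $1$. Choose a dense open $S\subset Y^\circ$ on which each $g\in\Sigma$ induces an open immersion $S\to Y^\circ$. Let $X^g\to S$ be the pull-back of $X^\circ\to Y^\circ$ under this immersion. Then $g$ is a birational map $X^1\dashrightarrow X^g$ over $S$. Let
\[
Z_\Sigma\subset\prod_{g\in\Sigma}X^g\qquad\text{(fiber product over $S$)}
\]
be the closure of the joint graph of these maps. Let $G_\Sigma$ be the identity component of the stabilizer of $(Z_\Sigma)_k$ in $\prod_g\Aut(X^g_k)$. As $Z_\Sigma$ projects birationally to each factor, the projection to the factor $g=1$ identifies $G_\Sigma$ with a closed subgroup of $\Aut^0(X_k)$, where $X_k=X^1_k$ is the generic fiber.

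We claim that $G_\Sigma$ has a dense orbit over $\bar k$. Write $Z=Z_\Sigma$. Since $g_*v_i\in V$, after shrinking $S$ each $v_i$ is regular on every $X^g$, and all these vector fields lift the same vector field on $S$. So $v_i$ defines a vector field on the fiber product, which is tangent to $Z$. We may also assume that $Z$ is flat over $S$.

Choose a very general point $z\in Z$, so that its leaf is Zariski dense, and let $s\in S$ be its image. Fix relative polarizations on the $X^g$. Let $I\to S$ be the scheme whose points over $s'$ are the tuples of isomorphisms
\[
\varphi_g:X^g_s\longrightarrow X^g_{s'}\qquad(g\in\Sigma)
\]
such that $\prod\varphi_g$ maps $Z_s$ onto $Z_{s'}$, and the graph of each $\varphi_g$ has the same Hilbert polynomial as the graph of the identity. It is of finite type.

The fibers $X^g_s$ are compact. So for small $t\in\C^r$ the flow
\[
\exp(t_1v_1)\circ\dots\circ\exp(t_rv_r)
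\]
is defined along each of them, and it gives a point of $I$. Therefore the image of the evaluation morphism $I\to Z$, $\varphi\mapsto\varphi(z)$, contains the germ of the leaf through $z$. Hence this morphism is dominant, and so is $I_{\bar k}\to Z_{\bar k}$. Any two points of $I_{\bar k}$ differ by an element of the stabilizer of $Z_{\bar k}$. As $I_{\bar k}$ is of finite type, it is contained in finitely many $G_\Sigma$-orbits. Thus finitely many $G_\Sigma$-orbits cover a dense subset of the irreducible variety $Z_{\bar k}$. This proves the claim.

\textbf{Step 3: all symmetries.} The connected groups $G_\Sigma\subset\Aut^0(X_k)$ decrease as $\Sigma$ grows. Choose $\Sigma_0$ such that $G=G_{\Sigma_0}$ has minimal dimension. Then $G_\Sigma=G$ for every $\Sigma\supset\Sigma_0$. Let $O$ be the open orbit of $G$.

Let $h\in\Gamma$ induce $\sigma$ on $k$, and take $\Sigma=\Sigma_0\cup\Sigma_0h$. The projection to the factors indexed by $\Sigma_0h$ maps $(Z_\Sigma)_k$ birationally onto $(Z_{\Sigma_0})_k^\sigma$. It therefore induces an injective homomorphism $G=G_\Sigma\to G^\sigma$, for which $h:X_k\dashrightarrow X_k^\sigma$ is equivariant. The two groups are connected of the same dimension, so this homomorphism is an isomorphism. An equivariant birational map restricts to an isomorphism of the open orbits. Hence $\Gamma$ is fiberwise affine.

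\textbf{Step 4: the kernel.} If $\Sigma\subset\Gamma_2$, then $X^g=X^1$ and $g_*v_i=v_i$ for all $g\in\Sigma$. So the flows in Step 2 act in the same way on all factors, and we can repeat that step with the extra condition that all $\varphi_g$ are equal. It shows that the identity component of the centralizer of $\Sigma$ in $\Aut^0(X_k)$ has a dense orbit.

Minimizing the dimension again, we find a connected subgroup $C\subset\Aut^0(X_k)$ which commutes with all of $\Gamma_2$ and has a dense orbit $C/H$ over $\bar k$. Then $\Gamma_2$ embeds in the group of $C$-equivariant automorphisms of $C/H$, which is the algebraic group $N_C(H)/H$.
\end{proof}

In rank one, the only remaining case is that of a numerically trivial canonical divisor. An \emph{affine map} between commutative algebraic groups is an isomorphism of algebraic groups followed by a translation.

\begin{proposition}\label{rankone}
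Suppose that $\cF$ has rank one and $Y$ is a point. Then $\Gamma$ is fiberwise affine with $O=G$ commutative, and $\Gamma$ is metabelian.
\end{proposition}

\begin{proof}
We have $K_{\cF}\equiv0$, and we first check that $K_{\cF}$ is torsion. This is clear if $\Pic^0(X)=0$. Otherwise there is a non-constant morphism from $X$ to an abelian variety. As $\cF$ has no first integral, the pull-back of some invariant $1$-form gives a non-zero section of $\cO_X(K_{\cF})$. Then $K_{\cF}\sim0$.

Let $m$ be the order of $K_{\cF}$, and let $\widetilde X\to X$ be the associated cyclic quasi-\'etale cover. The foliation on $\widetilde X$ is generated by a global vector field $v$, whose $m$-th tensor power is dual to a generator of $H^0(X,mK_{\cF})$. Since $\cF$ has canonical singularities, $\Gamma$ preserves this one-dimensional space. So each element of $\Gamma$ lifts to $\widetilde X$, and every lift $g$ satisfies $g_*v=\lambda_gv$ for some $\lambda_g\in\C^*$.

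Let $G$ be the Zariski closure of $\exp(\C v)$ in $\Aut^0(\widetilde X)$. It is connected and commutative. It has a dense orbit because $v$ has a Zariski dense leaf. As the action is faithful, we can identify this orbit with $G$.

For a lift $g$, consider the closed subgroup
\[
H_g=\{(a,b)\in G\times G\mid g\circ a=b\circ g\}.
\]
Both projections $H_g\to G$ are injective. They are surjective because $H_g$ contains $(\exp(tv),\exp(\lambda_gtv))$ for all $t$. So $H_g$ is the graph of an automorphism of $G$, and $g$ is affine. If $\lambda_g=1$, this automorphism is the identity and $g$ is a translation. Hence the group of lifts is metabelian, and so is $\Gamma$.
\end{proof}

For co-rank one we use the following special case of a theorem of Druel and Ou. The other alternatives in their statement have a non-zero algebraic part.

\begin{theorem}[{\cite[Theorem 1.1]{DO22}}]\label{DO}
Let $\cG$ be a purely transcendental foliation of co-rank one on a projective klt variety $F$. Suppose that $\cG$ has canonical singularities and $K_{\cG}\equiv0$. Then some quasi-\'etale cover of $F$ is an equivariant compactification of a connected commutative algebraic group, on which the pulled back foliation is defined by an invariant $1$-form.
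\end{theorem}

We also need an elementary observation.
\begin{enumerate}
\item[$(*)$] If an invariant $1$-form on a commutative algebraic group vanishes on an irreducible subvariety $W$, then it vanishes on the connected algebraic subgroup generated by $W-W$.
\end{enumerate}
Indeed, that subgroup is dominated by $W^{2N}$ under the alternating sum for $N\gg0$, and the form pulls back to zero.

\begin{proposition}\label{corankone}
Suppose that $\cF$ has co-rank one and that the geometric generic fiber $F$ of $\pi$ has dimension at least two. Then $\Gamma$ is fiberwise affine with $O=G$ commutative, and $\Gamma_2$ is metabelian.
\end{proposition}

\begin{proof}
\textbf{Step 1: the foliation on $F$.} The variety $F$ is klt. Since $\cF$ is purely transcendental, the fibers of $\pi$ are not tangent to it, and it induces a foliation $\cG$ of co-rank one on $F$. The algebraic part of $\cG$ is Galois invariant, so it is defined over $k$ and gives an algebraically integrable subfoliation of $\cF$. Hence $\cG$ is purely transcendental.

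Restrict to $F$ the twisted $1$-form which defines $\cF$, and let $B\geqslant0$ be the divisorial part of its zero scheme. By adjunction, $K_{\cG}\sim K_{\cF}|_F-B$. On any resolution of $F$, the canonical divisor of the foliation is pseudo-effective. Since $K_{\cF}|_F\equiv0$, intersecting with a general complete intersection curve of $F$ gives $B=0$. Thus $K_{\cG}$ is $\Q$-Cartier and numerically trivial. On any resolution, the discrepancy divisor of $\cG$ is then exceptional and pseudo-effective, hence effective. So $\cG$ has canonical singularities.

By Theorem \ref{DO}, there are a connected commutative algebraic group $G$ and a generically finite dominant map $G\to F$, such that the pull-back of $\cG$ is defined by an invariant $1$-form $\omega$. This form is closed. It vanishes on no positive-dimensional algebraic subgroup, because $\cG$ is purely transcendental.

\textbf{Step 2: a canonical cover.} Put $K=\bar k(F)$, and fix an algebraic closure $\overline K\supset\bar k(G)$. Let $\alpha$ be a rational $1$-form on $F$ defining $\cG$, and write $\omega=u\alpha$. If $u'\in\overline K^*$ and $u'\alpha$ is closed, then $u'/u$ is an algebraic first integral of $\cG$, so it is constant. Hence the field $E=K(u)$ depends only on $(F,\cG)$. All conjugates of $u$ are constant multiples of $u$, so $E/K$ is cyclic.

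Consider any $E$-embedding $\bar k(G)\to\overline K$. Together with the inclusion, it gives two dominant maps $a,b:W\dashrightarrow G$ from a common variety, with $a^*\omega=b^*\omega$. By $(*)$, the map $a-b$ is constant. So every such embedding is induced by a translation, and $E=\bar k(G/\Lambda)$ for a finite subgroup $\Lambda\subset G$. Replacing $G$ by $G/\Lambda$, we assume $E=\bar k(G)$.

\textbf{Step 3: the lifts are affine.} Each map $g:F\dashrightarrow F^\sigma$ sends $\cG$ to $\cG^\sigma$. By Step 2 it lifts to a birational map $\tilde g:G\dashrightarrow G^\sigma$, and every lift satisfies $\tilde g^*\omega^\sigma=\lambda\omega$ for some $\lambda\in\bar k^*$. By $(*)$, the graph of $\tilde g$ lies in a coset of a connected subgroup $H\subset G\times G^\sigma$ on which
\[
\lambda\,\mathrm{pr}_1^*\omega-\mathrm{pr}_2^*\omega^\sigma
\]
vanishes. Then $\omega^\sigma$ vanishes on the kernel of $H\to G$, so this kernel is finite. Hence $\dim H=\dim G$, and the graph is dense in the coset. Both projections of $H$ are therefore birational homomorphisms, hence isomorphisms. So $\tilde g$ is affine.

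Finally, take $g\in\Gamma_2$ and $\sigma=\mathrm{id}$. If $\lambda=1$ and $\psi$ is the linear part of $\tilde g$, then $\omega$ vanishes on $(\psi-\mathrm{id})(G)$, so $\psi=\mathrm{id}$. Thus the group of lifts of $\Gamma_2$ is metabelian, and so is $\Gamma_2$.
\end{proof}

\section{Proof of the Main Theorem}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{MT}]
We may replace $(X,\cF)$ by a minimal model. By Lemma \ref{fixed}, $\Gamma$ fixes $K_{\cF}$. So (1) follows from Theorem \ref{base}.

For (2), suppose first that $\cF$ has rank one. If $\dim Y>0$, then $\cF$ is not tangent to the fibers of $\pi$, since it has no first integral. So Proposition \ref{transverse} applies. If $\dim Y=0$, Proposition \ref{rankone} applies.

Now suppose that $\cF$ has co-rank one. If the fibers of $\pi$ have dimension at most one, then $\cF\to\pi^*T_Y$ is generically injective, since $\cF$ is purely transcendental. So Proposition \ref{transverse} applies again. Otherwise we use Proposition \ref{corankone}.

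In every case the assertion on the kernel follows from the same proposition, using $\bar k\cong\C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT2}]
By Theorem \ref{existence}, $\cF$ has a minimal model, and its rank or co-rank is one. Apply Theorem \ref{MT}. If $\dim Y=3$, we are in case (1). Otherwise Lemma \ref{lowdim} shows that we are in case (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Let $\cF$ be the invariant foliation. Its algebraic part and its field of first integrals define $\Gamma$-equivariant fibrations. By primitivity, $\cF$ is fully transcendental. So Theorem \ref{MT} applies, and $\dim Y$ is $3$ or $0$. In the first case we have the first alternative.

Suppose that $Y$ is a point. By Propositions \ref{rankone} and \ref{corankone}, $X$ is birational to $G/\mu$, where $G$ is a connected commutative algebraic group and $\mu$ is a finite cyclic group of affine maps. Moreover, $\Gamma$ lifts to a group of affine maps normalizing $\mu$.

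The maximal torus and the maximal unipotent subgroup of $G$ are stable under all automorphisms of $G$. So their cosets give $\Gamma$-equivariant fibrations of $X$. By primitivity, $G$ is an abelian variety, a vector group or a torus. In the first two cases, $\Gamma$ acts by automorphisms on $G/\mu$ or on $\PP^3/\mu$, and hence on a functorial resolution. The third case is the second alternative.

Dynamical degrees are unchanged by generically finite semi-conjugacy \cite{DN11}. The first dynamical degree is the spectral radius of $g^*$ on $N^1$ for a pseudo-automorphism of a $\Q$-factorial projective variety, and the spectral radius of the exponent matrix for a monomial map. In both cases it is an algebraic integer. Finally, $\lambda_2(g)=\lambda_1(g^{-1})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Let $\Gamma_1$ be the kernel of the action on $N^1(Y)$, and $\Gamma_2$ the kernel of the action on $Y$. A pseudo-automorphism which fixes an ample class is an automorphism, and the automorphisms fixing a given ample class form an algebraic group. Together with Theorem \ref{MT}, this gives the first assertion.

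Every subgroup of $\GL_N(\C)$ is virtually solvable or contains a non-abelian free group \cite{Tit72}. This property passes to extensions: free subgroups lift from quotients, and an extension of virtually solvable groups is virtually solvable. By Chevalley's structure theorem it holds for all complex algebraic groups. Hence it holds for $\Gamma$.
\end{proof}

\section{Examples}

We show that the fibration in Theorem \ref{MT} cannot be avoided, and that the hypothesis in its second part is needed.

\begin{example}[cf. {\cite[Exemple 1.3]{CF03}}]
Let $B\in\GL_3(\Z)$ have irreducible characteristic polynomial, and let $(a_1,a_2,a_3)$ be an eigenvector. Its entries are linearly independent over $\Q$. So $\sum a_ix_i\partial_{x_i}$ defines a fully transcendental foliation on $\PP^3$, which is preserved by the monomial map $g$ with matrix $B$.

The map $g$ is not a pseudo-automorphism of any projective terminal model. Indeed, such a model is rational, so the form $\bigwedge dx_i/x_i$ has a non-empty polar divisor on it. Its components define toric valuations, and a pseudo-automorphism would permute them. But $B$ has no non-zero periodic vector. So the second alternative of Theorem \ref{MT2} is needed.
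\end{example}

On a surface, a fully transcendental foliation whose group cannot be regularized always comes from a linear foliation on a torus \cite[Theorem 1.2]{CF03}. The next example shows that this fails in dimension three.

\begin{example}
Let $\cF$ be the foliation on $\PP^3$ defined by
\[
v=\partial_x+xy\,\partial_y+z\,\partial_z.
\]
Its general integral curve $(t,be^{t^2/2},ce^t)$ is Zariski dense. The map $g(x,y,z)=(x+1,yz,z)$ preserves $v$. We claim that $0<\dim Y<3$.

The degree of $g^n$ grows linearly in $|n|$. This is impossible for a pseudo-automorphism of a $\Q$-factorial projective variety. Indeed, after passing to an iterate we would have $(g^n)^*H\equiv H+n\beta$ for an ample class $H$, some $\beta\not\equiv0$ and all $n\in\Z$. Then both $\beta$ and $-\beta$ would be pseudo-effective. Hence $\dim Y<3$.

Suppose that $Y$ is a point. By the proof of Proposition \ref{rankone}, $\cF$ pulls back to a translation invariant foliation on a commutative algebraic group $G$ covering $\PP^3$. As there is no first integral, the closed rational $1$-forms vanishing on this foliation are the constant linear combinations of two invariant ones. Thus $dz/z-dx$ and $dy/y-x\,dx$ are invariant. They have no residues on $G$, so $y$ and $z$ are units on $G$, and hence constant multiples of characters. Then $dx$ and $x\,dx$ are both invariant, which forces $x$ to be constant. This is a contradiction.
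\end{example}

\begin{example}
Let $E$ be an elliptic curve, and let $\cF$ be given by the projection $E\times\PP^2\to\PP^2$. This is a minimal model with $K_{\cF}\sim0$, so $Y$ is a point. Here $\BirAut_{\cF}(X)$ contains the plane Cremona group, which is neither metabelian nor a subgroup of an algebraic group. So Theorem \ref{MT}(2) fails without the transcendence hypothesis.
\end{example}

\end{document}
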